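\documentclass[12pt, oneside]{amsart}

\usepackage[T1]{fontenc}
\usepackage{mathpazo}
\usepackage{amsthm,amssymb,amsfonts}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\tl}{\triangleleft}

\title[Free symbols at infinity]{Free symbols at infinity and simple Lie algebras of cohomological dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

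\begin{document}

\begin{abstract}
Let $A$ and $B$ be vector spaces of finite dimension at least two in characteristic zero. Consider a Lie algebra generated by $A\oplus B$ whose only relations prescribe each bracket $[a,b]$ as a linear combination of the generators. We show that, for a dense open set of prescriptions, the augmentation ideal is the only non-zero proper ideal of the enveloping algebra. In particular we obtain finitely presented simple Lie algebras of cohomological dimension two, which are counterparts of the simple groups of Burger and Mozes.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Our main results}
Vector fields on a smooth irreducible affine variety of positive dimension form a simple Lie algebra \cite{Jordan}. Bouaziz \cite{Bouaziz} has shown that it is finitely generated, by studying its symbols along a divisor at infinity. For the punctured line, with basis $L_n=-z^{n+1}\partial_z$, each of the two points at infinity contributes one half of the algebra. The halves are generated by $A=\langle L_1,L_2\rangle$ and $B=\langle L_0,L_{-1},L_{-2}\rangle$, and they are glued by the rule
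$$[A,B]\subset A+B.$$
The halves are far from free, and their cohomological dimension is infinite \cite{Goncharova}. We ask what happens when one keeps the gluing rule and makes both halves free.

Let $k$ be a field of characteristic zero, let $A$ and $B$ have dimensions $p,q\geq2$, and put $V=A\oplus B$. For $\mu\in\Hom(A\otimes B,V)$ define
$$L_\mu=\big\langle\, V\ \big|\ [a,b]=\mu(a\otimes b)\ \text{ for } a\in A,\ b\in B\,\big\rangle.$$
So $L_0$ is a product of two free Lie algebras, and a suitable $L_\mu$ maps onto the Witt algebra. The general member behaves like neither.

\begin{theorem}\label{main}
For all $p,q\geq2$ there is a non-empty Zariski open subset $\mathcal U\subset\Hom(A\otimes B,V)$, defined over $\mathbf Q$, such that for $\mu\in\mathcal U(k)$ the Lie algebra $L_\mu$ is simple and has cohomological dimension two.
\end{theorem}

The smallest examples have four generators and four relations. The simplicity assertion has the following much stronger form.

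\begin{theorem}\label{ideals}
Let $\mu\in\mathcal U(k)$ and $L=L_\mu$.
\begin{enumerate}
\item The only prime Poisson ideals of $\Sym(L)$ are $0$ and $L\Sym(L)$.
\item The only two-sided ideals of $U(L)$ are $0$, the augmentation ideal and $U(L)$.
\end{enumerate}
In particular, every module on which $L$ acts non-trivially is faithful over $U(L)$.
\end{theorem}

\begin{remark}
The set $\mathcal U$ is cut out by three explicit rank conditions, given in Definition \ref{conditions}. In the appendix we show that over $\mathbf C$ each pair $(p,q)$ yields uncountably many isomorphism classes.
\end{remark}

\subsubsection{Some comments on prior work}
Burger and Mozes \cite{BM} constructed finitely presented simple groups of cohomological dimension two, as lattices in products of two trees. We borrow their plan, which is to show first that proper quotients are finite and then that finite quotients do not exist. For groups the second step is arranged by inserting a specially built subgroup that is not residually finite, such as that of Wise \cite{Wise}. For Lie algebras it turns out to follow from an open condition.

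The closest Lie algebras are Kac's simple contragredient algebras with free positive and negative parts \cite{Kac80}, and one of them is an ingredient of our proof. They are finitely presented, but they have a Cartan subalgebra, of dimension $r\geq1$ say. The argument of Lemma \ref{cd} shows that their cohomological dimension is $r+2$. We know of no earlier finitely presented simple Lie algebra of cohomological dimension two.

The conclusion of Theorem \ref{ideals}(2) was proved for non-diagonal locally simple Lie algebras by Penkov and Petukhov \cite{PP}, and like them we approach it through Poisson ideals. It fails for vector fields, since the action on functions has a non-zero annihilator. The resulting ideals of the Witt algebra are studied in \cite{IS}, and the affine Kac--Moody case in \cite{BS}.

We prove nothing new about the algebras of vector fields themselves, and we do not treat positive characteristic.

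\subsection{Our objects of study and a sketch of the methods}
The algebra $L$ is the direct sum, as a vector space, of the free Lie algebras $\fa$ on $A$ and $\fb$ on $B$. Filter $L$ by degree in $\fa$, which plays the part of pole order at one of two ends. Elements of $\fb$ then have symbols of non-positive degree. For general $\mu$ these symbols include the lowering operators of Kac's algebra, and each such operator acts surjectively on $\fa$ in high degrees.

From this we deduce our main technical result, Proposition \ref{confined}: a non-zero subspace of $L$ which is an ideal up to errors of finite rank has finite codimension. It applies to ideals. It also applies to the conormal space of a non-zero prime Poisson ideal, which therefore produces an action of $L$ by vector fields on a finite dimensional variety. Such vector fields have polynomial growth, so the action is trivial. Finally we pass from $\Sym(L)$ to $U(L)$ by comparing the sizes of consecutive symmetric powers of $\fa$.

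\section{Basics and notation}

We write $L=L_\mu$ and $U=U(L)$. The free Lie algebras $\fa$ and $\fb$ are graded by length, and $\fa_{\leq n}=\fa_1\oplus\cdots\oplus\fa_n$. Every statement below has a mirror image in which $A$ and $B$ are exchanged.

\subsection{The two halves}

\begin{lemma}\label{halves}
The algebras $\fa$ and $\fb$ embed in $L$, and $L=\fa\oplus\fb$. For $m,n\geq1$,
\begin{equation}\label{bounded}
[\fa_{\leq m},\fb_{\leq n}]\subset\fa_{\leq m}+\fb_{\leq n}.
\end{equation}
\end{lemma}

\begin{proof}
The rewriting rules $ba\mapsto ab-\mu(a\otimes b)$ for $U$ have no overlaps. By the diamond lemma, multiplication $T(A)\otimes T(B)\to U$ is bijective. Hence $\fa$ and $\fb$ embed and meet in zero. The identity
$$[b,[a,u]]=[[b,a],u]+[a,[b,u]]$$
gives $[B,\fa_{\leq m}]\subset\fa_{\leq m}+B$ by induction on $m$. The mirror image of this is the case $m=1$ of \eqref{bounded}. The general case follows by induction from $[[a,u],w]=[a,[u,w]]-[u,[a,w]]$. Thus $\fa+\fb$ is a subalgebra, and it contains $V$.
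\end{proof}

\begin{lemma}\label{cd}
For every $\mu$, the Lie algebra $L$ has cohomological dimension two.
\end{lemma}

\begin{proof}
Consider the complex
$$0\to U\otimes A\otimes B\to U\otimes V\to U\to k\to0,$$
in which $1\otimes a\otimes b\mapsto a\otimes b-b\otimes a-1\otimes\mu(a\otimes b)$. Filter it by length. The associated graded of $U$ is the algebra $T(A)\otimes T(B)$. That of the complex is the tensor product of the resolution $T(A)\otimes A\to T(A)$ of $k$ with its mirror image. So the complex is exact.

The map $T(A)\to A^*\otimes T(A)$ dual to this resolution is injective and not surjective. Applying $\Hom_U(-,U)$ to our free resolution thus gives a filtered complex whose associated graded has non-zero cohomology in degree two and nowhere else. Hence $H^2(L,U)\neq0$.
\end{proof}

\subsection{Symbols at one end}
We use the filtration of Weisfeiler \cite{Weisfeiler} attached to $\fb$. For $n\geq0$ set
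$$F^n=\fa_{\leq n}+\fb,\qquad F^{-n-1}=\{w\in\fb:[w,A]\subset F^{-n}\}.$$
This is an increasing filtration, and $[A,F^j]\subset F^{j+1}$ for all $j$. Hence $[\fa_{\leq n},F^j]\subset F^{j+n}$. Also $[\fb,F^j]\subset F^j$ for $j\geq0$, by \eqref{bounded}. For $i,j\leq0$, the inclusion $[F^i,F^j]\subset F^{i+j}$ follows by induction on $-i-j$ from
$$[[F^i,F^j],A]\subset[F^i,F^{j+1}]+[F^{i+1},F^j].$$
So $F$ is a Lie filtration. We write $G=\Gr^FL$, so that $G_{>0}=\fa$.

For $w\in\fb$ and $a\in A$ write $[w,a]=w_0(a)+w\tl a$, with $w_0(a)\in A$ and $w\tl a\in\fb$. Put $w_1(a)=(w\tl a)_0$. Then
$$G_0=\{w_0:w\in\fb\}\subset\gl(A),\qquad G_{-1}=\{w_1:w_0=0\}\subset\Hom(A,\gl(A)),$$
and their brackets with $G_1=A$ are given by evaluation. The Jacobi identity gives $[w,v]_0=[w_0,v_0]$ and
$$[w,v]\tl a=w\tl v_0(a)+[w,v\tl a]-v\tl w_0(a)-[v,w\tl a].$$
It follows that $w\mapsto(w_0,w_1)$ is a homomorphism $\fb\to\gl(A)\ltimes\Hom(A,\gl(A))$.

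There are two contractions $\Hom(A,\gl(A))\to A^*$. They send $\varphi\otimes X$ to $(\tr X)\varphi$ and to $\varphi\circ X$. Composing with them gives a homomorphism
$$j_A:\fb\to\gl(A)\ltimes(A^*\oplus A^*).$$
Its mirror image is denoted $j_B$.

\subsection{Three open conditions}

\begin{definition}\label{conditions}
Let $\mathcal U$ be the set of $\mu$ with the following properties.
\begin{itemize}
\item[(a)] The maps $j_A$ and $j_B$ are surjective.
\item[(b)] The map $\mu$ is surjective.
\item[(c)] No non-zero symmetric bilinear form $\kappa$ on $V$ satisfies
$$\kappa([a,b],a)=\kappa([a,b],b)=0\quad\text{for all }a\in A,\ b\in B.$$
\end{itemize}
\end{definition}

Each condition says that a matrix whose entries are rational polynomials in $\mu$ has maximal rank. So each is open and is preserved by extension of the ground field.

\begin{lemma}\label{nonempty}
The set $\mathcal U(\mathbf Q)$ is non-empty.
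\end{lemma}

\begin{proof}
Since the parameter space is an affine space, it is enough to satisfy the conditions separately. Fix bases $a_i$ of $A$ and $b_j$ of $B$.

We start with $j_A$. Let $X=\mathrm{diag}(1,2,\dots,2^{p-1})$, and let $Y$ have zero diagonal and all other entries $1$. The numbers $2^i-2^j$ with $i\neq j$ are distinct and $\tr X\neq0$, so $X$ and $Y$ generate $\gl(A)$. Let $\varphi\in A^*$ be the sum of the coordinates, and set
$$[b_1,a]=Xa,\qquad[b_2,a]=Ya+\varphi(a)b_1,\qquad[b_j,a]=0\quad(j\geq3).$$
Then $j_A(b_1)=(X,0,0)$ and $j_A(b_2)=(Y,(\tr X)\varphi,\varphi\circ X)$. Suppose $j_A$ is not onto. Its image then meets $A^*\oplus A^*$ in a proper submodule, which is killed by some non-zero combination $\lambda$ of the two projections to $A^*$. Applying $\lambda$ to the image gives the graph of a cocycle $\gamma:\gl(A)\to A^*$. The cocycle identity gives $\gamma(Z)=-Z\cdot\gamma(\Id)$ for all $Z$. As $\gamma(X)=0$ and $X$ is invertible, $\gamma=0$. But $\gamma(Y)\neq0$, because $\varphi$ and $\varphi\circ X$ are independent. So $j_A$ is onto, and the mirror example deals with $j_B$.

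For (b) and (c) we use a Lie version of the relations of Higman \cite{Higman}:
$$[a_1,b_1]=b_1,\quad[b_1,a_2]=a_2,\quad[a_2,b_2]=b_2,\quad[b_2,a_1]=a_1,$$
$$[b_1,a_i]=a_i\quad(i\geq3),\qquad[a_1,b_j]=b_j\quad(j\geq3).$$
The remaining brackets $[a_i,b_j]$ are zero. Every basis vector $v$ has a partner $v'$ on the other side with $[v',v]=v$, which proves (b).

Let $\kappa$ be as in (c). Then $\kappa(v,v')=0$. If $w$ is a basis vector on the same side as $v$, polarisation gives $\kappa(v,w)=-\kappa([v',w],v)$. Here $[v',w]$ is $w$, $-v'$ or $0$, and in each case $\kappa(v,w)=0$. If $w$ is on the other side and neither vector is the partner of the other, then $[w,v]=0$. Polarisation now gives $\kappa(v,w)=-\kappa([w,v],v')=0$. Hence $\kappa=0$.
\end{proof}

\section{Some graded algebra}

The results of this section do not involve $\mu$. We use two classical facts \cite{Reutenauer}: commuting elements of a free Lie algebra are proportional, and $\dim\fa_n\sim p^n/n$.

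\subsection{Kac's algebra}
Let $K$ be generated by $h$ and $e_i,f_i$ for $1\leq i\leq p$, with relations
$$[h,e_i]=e_i,\qquad[h,f_i]=-f_i,\qquad[f_i,e_j]=\delta_{ij}h.$$
It is graded by the eigenvalues of $\ad h$.

\begin{proposition}[Kac]\label{kac}
The subalgebras $K_{>0}$ and $K_{<0}$ are free on the $e_i$ and on the $f_i$ respectively. There is an invariant symmetric form on $K$ which pairs $K_n$ perfectly with $K_{-n}$ for every $n\neq0$.
\end{proposition}

\begin{proof}
Let $C$ be the $p\times p$ matrix with all entries $1$. In the notation of \cite{Kac90}, $K$ is the derived algebra of $\tilde{\mathfrak g}(C)$ modulo the span of the central elements $h_i-h_j$. Freeness is \cite[Theorem 1.2]{Kac90}, and \cite[Theorem 2.2]{Kac90} supplies the form on $\tilde{\mathfrak g}(C)/\mathfrak r$. By \cite[Proposition 9.11]{Kac90}, $\mathfrak r$ is generated by its components of weights $\pm\alpha$, where $\alpha$ is positive, not simple, and satisfies $(\alpha|\alpha)=2(\rho|\alpha)$. For $\alpha$ of height $n$ this equation reads $n^2=n$, so $\mathfrak r=0$; see also \cite{Kac80}. Everything is defined over $\mathbf Q$, so the statement holds over $k$.
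\end{proof}

\begin{lemma}\label{onto}
Let $0<n<m$. For non-zero $u\in K_n$ and $z\in K_{-n}$, the maps
$$\ad u:K_{-m-n}\to K_{-m},\qquad\ad z:K_{m+n}\to K_m$$
are surjective.
\end{lemma}

\begin{proof}
Up to sign their transposes are $\ad u:K_m\to K_{m+n}$ and $\ad z:K_{-m}\to K_{-m-n}$. These are injective, since $K_{>0}$ and $K_{<0}$ are free and $m\neq n$.
\end{proof}

\subsection{Ideals attached to a free Lie algebra}

\begin{lemma}\label{nil}
Let $I$ be an ideal of $\Sym(\fa)$ which is stable under $\ad\fa$ and contains $a_1^N,\dots,a_p^N$, where $N\geq1$. Then $I$ contains $\Sym^M(\fa)$ for $M=2p(2N-1)$.
\end{lemma}

\begin{proof}
We recall a standard fact of differential algebra \cite[Chapter I]{Kaplansky}. If an ideal of a commutative $\mathbf Q$-algebra is stable under a derivation $\delta$ and contains $x^N$, then it contains $(\delta x)^{2N-1}$. Thus $[y,a_i]^{2N-1}\in I$ for all $y\in\fa$. Any $x\in\fa$ has the form $\sum_i\lambda_ia_i+\sum_i[y_i,a_i]$, so $x^M\in I$. These powers span $\Sym^M(\fa)$.
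\end{proof}

\begin{lemma}\label{meets}
Every non-zero two-sided ideal of $T(A)$ contains a non-zero element of $\fa$.
\end{lemma}

\begin{proof}
Take a non-zero element of the ideal, and let $s$ be the length of its leading word in the degree-lexicographic order. We may assume $s\geq1$. Modulo the ideal, $T(A)_{\leq n}$ is spanned by the words of length at most $n$ which avoid this word. There are $O(n\theta^n)$ of them, where $\theta=(p^s-1)^{1/s}<p$. For large $n$ this is less than $\dim\fa_n$.
\end{proof}

\section{Confined subspaces and finite dimensional quotients}

\subsection{Confined subspaces}
We adapt a term which Hartley and Zalesskii \cite{HZ} use for subgroups.

\begin{definition}
A subspace $S\subset L$ is \emph{confined} if $([x,L]+S)/S$ is finite dimensional for every $x\in S$.
\end{definition}

The following lemma is the main use of condition (a).

\begin{lemma}\label{embed}
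If $j_A$ is surjective, then $G_0=\gl(A)$ and there is a graded homomorphism $K\to G$ which maps $K_{>0}$ isomorphically onto $\fa$ and is injective on $K_{<0}$.
\end{lemma}

\begin{proof}
Surjectivity of $j_A$ says that $G_0=\gl(A)$ and that the submodule $G_{-1}\subset\Hom(A,\gl(A))$ maps onto $A^*\oplus A^*$. The module $\Hom(A,\gl(A))$ is semisimple and contains $A^*$ with multiplicity two. So $G_{-1}$ contains the whole isotypic component, and in particular $A^*\otimes\Id$. The assignment
$$e_i\mapsto a_i,\qquad h\mapsto\Id,\qquad f_i\mapsto a_i^*\otimes\Id$$
respects the relations of $K$. It is an isomorphism in positive degrees and is injective in degree $-1$.

Suppose that $n\geq2$ is minimal such that some non-zero $x\in K_{-n}$ lies in the kernel. Then $[e_i,x]=0$ for all $i$. So $x$ is orthogonal to $K_n=[K_1,K_{n-1}]$, contradicting Proposition \ref{kac}.
\end{proof}

\begin{proposition}\label{confined}
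If $\mu$ satisfies \textup{(a)}, then every non-zero confined subspace $S\subset L$ has finite codimension.
\end{proposition}

\begin{proof}
Take $0\neq x\in S$. By symmetry we may assume that its component in $\fa$ is non-zero, with top term $u\in\fa_n$. Then $x\in F^n$ has symbol $u$. We regard $K_{<0}$ and $K_{>0}$ as subalgebras of $G$.

By Lemma \ref{onto}, for each $m>n$ there is $y_m\in F^{-m-n}$ whose symbol lies in $K_{-m-n}$ and does not commute with $u$. Then $[y_m,x]\in F^{-m}$ has a non-zero symbol in $K_{-m}$. Since $S$ is confined, some non-trivial linear combination $z$ of these elements lies in $S$. Let $m$ be the least index occurring in it. Then $z\in F^{-m}\subset\fb$ has a non-zero symbol in $K_{-m}$.

Choose $e$ with $z\in\fb_{\leq e}$, and let $v\in\fa_j$ with $j>m$. By Lemma \ref{onto} again, there is $v'\in\fa_{j+m}$ with $[z,v']\in v+F^{j-1}$. By \eqref{bounded}, the component of $[z,v']$ in $\fb$ lies in $\fb_{\leq e}$. Hence
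$$v\in[z,L]+\fa_{\leq j-1}+\fb_{\leq e}.$$
Induction on $j$ gives $\fa\subset[z,L]+\fa_{\leq m}+\fb_{\leq e}$. Since $z\in S$, the image of $\fa$ in $L/S$ is finite dimensional.

The element $z\in S$ has a non-zero component in $\fb$. The mirror argument, started from $z$, shows that the image of $\fb$ is finite dimensional too.
\end{proof}

\subsection{Finite dimensional quotients}

\begin{proposition}\label{noquot}
If $\mu\in\mathcal U(k)$, then $L$ has no non-zero finite dimensional quotient.
\end{proposition}

\begin{proof}
By (b), $L$ is perfect. A non-zero finite dimensional quotient would therefore map onto a non-zero semisimple Lie algebra, whose Killing form is non-zero. So it suffices to show that every invariant symmetric form $\kappa$ on $L$ vanishes.

Let $L_{\leq n}=\fa_{\leq n}+\fb_{\leq n}$, which is the span of the Lie words of length at most $n$ in $V$. By invariance, $\kappa$ vanishes once $\kappa(V,L_{\leq n})=0$ for all $n$. For $n=1$ this is condition (c). Let $n\geq2$ and assume it for $n-1$.

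For $a\in A$, $b\in B$ and $u\in\fa_{n-1}$ we have $\kappa(b,[a,u])=\kappa([b,a],u)=0$. So $\kappa(B,\fa_n)=0$. Now take $u\in\fa_n$ and expand
$$\kappa([b,a],u)+\kappa(a,[b,u])=0.$$
We have $[b,a]\in b_0(a)+B$ and $[b,u]\in b_0\cdot u+L_{\leq n-1}$, where $b_0$ acts on $\fa$ as a derivation. So the restriction of $\kappa$ to $A\otimes\fa_n$ is annihilated by every $b_0$. These operators generate $\gl(A)$, and $\Id$ acts on $A\otimes\fa_n$ by $n+1$. Hence $\kappa(A,\fa_n)=0$. The mirror argument gives $\kappa(V,\fb_n)=0$.
\end{proof}

\section{Proving the main theorems}

From now on $\mu\in\mathcal U(k)$.

\begin{proof}[Proof of Theorem \ref{main}]
The set $\mathcal U$ is non-empty by Lemma \ref{nonempty}, and $L$ has cohomological dimension two by Lemma \ref{cd}. A non-zero ideal of $L$ is confined, so it has finite codimension by Proposition \ref{confined}. By Proposition \ref{noquot} it is all of $L$.
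\end{proof}

\subsection{Poisson ideals}

\begin{proof}[Proof of Theorem \ref{ideals}(1)]
Let $P\neq0$ be a prime Poisson ideal and let $E$ be the fraction field of $\Sym(L)/P$. For $f\in\Sym(L)$ write $df=\sum_i x_i\otimes\partial f/\partial x_i\in L\otimes E$, where $(x_i)$ is a basis of $L$. Let $S$ be the $E$-span of the $df$ with $f\in P$, so that
$$(L\otimes E)/S=\Omega_{E/k}.$$
An element of $P\setminus\{0\}$ of least degree has a partial derivative outside $P$. Hence $S\neq0$.

Let $f\in P\cap\Sym(W)$, with $W\subset L$ finite dimensional, and choose the basis so that it extends a basis of $W$. For $y\in L$, the element $\{y,f\}=\sum_i[y,x_i]\,\partial f/\partial x_i$ lies in $P$. By the Leibniz rule,
$$d\{y,f\}\in[y,df]+W\otimes E.$$
So $S$ is confined in $L\otimes E$. Proposition \ref{confined}, applied over $E$, shows that $\Omega_{E/k}$ is finite dimensional. Thus $E$ has a finite transcendence basis $t_1,\dots,t_n$.

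Now $L$ acts on $E$ by derivations. A basis of $V$ acts by vector fields $\sum_jg_{ij}\,\partial/\partial t_j$. The field $k(t_j,g_{ij})$ is finite over $k(t_1,\dots,t_n)$, so it is stable under these vector fields. After inverting one element of $k[t_j,g_{ij}]$ we obtain a finitely generated algebra $R$ which is also stable. Filter $R$ by degree in its generators. There is a constant $c$ such that every Lie word of length $m$ in $V$ sends each $t_j$ into $R_{\leq cm}$. A derivation of $E$ is determined by its values on the $t_j$, so the image of $\fa_m$ has dimension polynomial in $m$.

The action therefore has a non-zero kernel. As $L$ is simple, the action is trivial. Hence $L=[L,L]\subset P$.
\end{proof}

\subsection{Two-sided ideals}
Below, $\Gr$ refers to the Poincar\'e--Birkhoff--Witt filtration, so that $\Gr U=\Sym(L)$.

\begin{lemma}\label{count}
Let $J$ be a two-sided ideal of $U$ such that $\Gr J$ contains $a_1^N,\dots,a_p^N$ for some $N\geq1$. Then $J\cap T(A)\neq0$.
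\end{lemma}

\begin{proof}
Choose $y_i=a_i^N+r_i\in J$, where $r_i$ is a sum of products of fewer than $N$ elements of $L$. Choose $e$ so that all these elements lie in $\fa_{\leq e}+\fb_{\leq e}$, and put $c=(N-1)e$. Let $W$ be the span of the products of fewer than $N$ elements of $\fb_{\leq e}$. It is finite dimensional and contains $1$. Let $T^j_n\subset T(A)$ be the span of the products of at most $j$ homogeneous elements of $\fa$, of total length at most $n$.

Let $u$ be a word of length $m$ in $A$, acting on $U$ by the adjoint action. We claim that
\begin{equation}\label{error}
u\cdot r_i\in T^{N-1}_{m+c}\,W.
\end{equation}
By the Leibniz rule and \eqref{bounded}, $u\cdot r_i$ is a sum of products of fewer than $N$ factors. Each factor lies in $\fb_{\leq e}$ or is homogeneous in $\fa$, and the factors from $\fa$ have total length at most $m+c$. Move the factors from $\fb_{\leq e}$ to the right. By \eqref{bounded}, the commutators which appear increase neither the number of factors nor this total length. This proves \eqref{error}.

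Let $M$ be as in Lemma \ref{nil}. By that lemma, a homogeneous element of $\Sym^M(\fa)$ of length $n$ is a sum of terms $g\,(u\cdot a_i^N)$. Here $g\in\Sym^{M-N}(\fa)$ is homogeneous, and the lengths of $g$ and $u$ add up to $n-N$. Lift $g$ to a homogeneous element $\tilde g$ of $T^{M-N}_n$. Then $\tilde g\,(u\cdot y_i)\in J$, and \eqref{error} gives
$$T^M_n\subset J+T^{M-1}_{n+c}\,W\qquad\text{for all }n.$$

Suppose that $J\cap T(A)=0$. Then $\dim T^M_n\leq\dim W\cdot\dim T^{M-1}_{n+c}$. For $0<t<1/p$ put $\ell(t)=\sum_n(\dim\fa_n)t^n$, and let $H_j(t)$ be the Hilbert series of $\Sym^j(\fa)$. We have
$$\sum_n(\dim T^j_n)\,t^n=\frac{H_0(t)+\cdots+H_j(t)}{1-t},\qquad\frac{\ell(t)^j}{j!}\leq H_j(t)\leq\ell(t)^j.$$
Multiplying our inequality by $t^n$ and summing yields
$$\frac{\ell(t)^M}{M!}\leq t^{-c}\dim W\,\big(1+\ell(t)+\cdots+\ell(t)^{M-1}\big).$$
This is impossible, because $\ell(t)\to\infty$ as $t\to1/p$.
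\end{proof}

\begin{proof}[Proof of Theorem \ref{ideals}(2)]
Let $J$ be a non-zero proper ideal. Then $\Gr J$ is a non-zero Poisson ideal. In characteristic zero, the radical of an ideal stable under a set of derivations is an intersection of stable prime ideals \cite[Chapter I]{Kaplansky}. By part (1), the radical of $\Gr J$ therefore contains $L$.

Lemma \ref{count} now gives $J\cap T(A)\neq0$, and Lemma \ref{meets} gives $J\cap L\neq0$. As $L$ is simple, $L\subset J$. So $J$ is the augmentation ideal.
\end{proof}

\appendix

\section{Moduli}

We show here that varying $\mu$ really does change the Lie algebra.

\begin{theorem}\label{moduli}
Let $k=\mathbf C$. The set of $\mu\in\mathcal U$ for which $L_\mu$ lies in a given isomorphism class is a countable union of constructible sets of dimension at most $p^2+q^2$. Since $\dim\mathcal U=pq(p+q)$ is larger, uncountably many classes occur.
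\end{theorem}

The proof rests on an infinitesimal statement.

\begin{lemma}\label{rigid}
Let $\mu\in\mathcal U$, and let $c:V\to L$ be a linear map such that
$$\phi(a\otimes b):=[c(a),b]+[a,c(b)]-c([a,b])\in V$$
for all $a\in A$ and $b\in B$. Then $c-\ad x\in\gl(A)\oplus\gl(B)$ for some $x\in L$. In particular $\phi$ is tangent to the orbit of $\mu$ under $\mathrm{GL}(A)\times\mathrm{GL}(B)$.
\end{lemma}

\begin{proof}
Subtracting an inner derivation from $c$ does not change $\phi$. Let $n\geq1$ be minimal such that $c(A)\subset F^n$ and $c(B)\subset F^{n-1}$, and suppose $n\geq2$. Let $\delta(a)\in\fa_n$ and $u_b\in\fa_{n-1}$ be the symbols of $c(a)$ and $c(b)$. Regard $\delta$ as a derivation of $\fa$. The vanishing of $\phi$ in $G_n$ says that
$$[b_0,\delta]=-\ad u_b.$$
So the class of $\delta$ modulo inner derivations is annihilated by $\gl(A)$. Since $\Id$ acts on it by $n-1$, we have $\delta=\ad u$ with $u\in\fa_{n-1}$. Replace $c$ by $c-\ad u$. Now $\delta=0$, and the displayed equation forces $u_b=0$. Thus $n$ has decreased.

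In this way we reach $c(A)\subset A+\fb$ and $c(B)\subset\fb$. The mirror procedure subtracts derivations $\ad w$ with $w\in\fb$, which preserves these two inclusions. It ends with $c(A)\subset A$ and $c(B)\subset B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{moduli}]
Fix $L'=L_\nu$ with $\nu\in\mathcal U$. Let $Z_n$ be the set of pairs $(\mu,s)$, with $\mu\in\mathcal U$ and $s:V\to L'_{\leq n}$ linear, such that
$$[s(a),s(b)]=s(\mu(a\otimes b))$$
and the generators of $L'$ lie in the span of the Lie words of length at most $n$ in $s(V)$. This set is constructible. Since $L_\mu$ is simple, each such $s$ defines an isomorphism $L_\mu\to L'$, and every isomorphism arises in this way for some $n$.

Divide $Z_n$ into finitely many smooth locally closed pieces, and let $(\dot\mu,\dot s)$ be tangent to one of them at $(\mu,s)$. Differentiating the relation shows that $c=s^{-1}\dot s$ satisfies the hypothesis of Lemma \ref{rigid}, with $\phi=\dot\mu$. So on each piece the projection to $\mathcal U$ has rank at most $p^2+q^2$ everywhere. This bounds the dimension of its image.
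\end{proof}

\end{document}
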